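\documentclass{article}

\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Diff}{\operatorname{Diff}^{+}}
\newcommand{\GL}{\operatorname{GL}^{+}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\dep}{\operatorname{depth}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
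\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}

\title{Axial factorization of diffeomorphisms and Ulam's approximation problem via cell controllability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A homeomorphism of $\R^d$ is \emph{axial} if it changes only one coordinate. In Problem~20 of the Scottish Book, Ulam asked whether finite compositions of axial maps approximate every homeomorphism of the plane, and of $d$-dimensional space. For uniform approximation, Eggleston showed in 1955 that the planar answer is negative. We prove that the answer is positive for every $d\ge5$. This follows from an exact statement: for $d\ge4$, every diffeomorphism of $\R^d$ is a composition of axial diffeomorphisms whose number is bounded in terms of $d$ alone. Nothing is assumed about its support or its growth. The proof adapts the principle of \emph{simultaneous cell controllability}, introduced for neural ODEs, to long curved tubes, which we compress onto their core arcs and then straighten all at once. As applications, affine coupling flows of fixed depth, and compositions of a fixed number of optimal transport maps, approximate all orientation-preserving diffeomorphisms locally uniformly for $d\ge4$. Dimension three remains open.
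\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{Expressivity and depth}

A basic way to build invertible maps of $\R^d$ is to modify one coordinate at a time. We call a homeomorphism $a$ of $\R^d$ \emph{axial in direction $i$} if it has the form
\begin{equation}\label{eq:axial}\tag{\textsc{axial}}
a(x)=(x_1,\dots,x_{i-1},\,g(x),\,x_{i+1},\dots,x_d).
\end{equation}
In Problem~20 of the Scottish Book \cite{Scottish}, Ulam asked whether every homeomorphism of the plane can be approximated by finite compositions of such maps, and he posed the same problem in higher dimensions. Eggleston \cite{Eggleston} settled the planar case. Approximation is possible for homeomorphisms of a closed square that fix its boundary, but uniform approximation on the whole plane can fail. To our knowledge, the uniform problem on $\R^d$ has not been answered for any $d\ge3$.

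The same maps serve as layers of normalizing flows in machine learning. There $g$ is often taken affine in the active variable, which gives the \emph{affine coupling layer} \cite{Dinh}
\begin{equation}\label{eq:coupling}\tag{\textsc{coupling}}
g(x)=e^{s(\hat x_i)}\,x_i+t(\hat x_i).
\end{equation}
Here $\hat x_i\in\R^{d-1}$ collects the other coordinates, and the functions $s,t$ are learned. The number of layers is the \emph{depth} of the flow. Universality theorems for diffeomorphisms let the depth grow with the target \cite{Teshima,Ishikawa}.

In both settings the difficulty lies in counting factors. A homeomorphism of $\R^d$ may restrict to more and more complicated maps on a sequence of disjoint balls, and one finite composition has to follow all of them. Cutting an isotopy into short time steps gives no bound that is uniform over these balls.

\subsubsection*{Axial maps as controlled flows}

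Let $\Diff(\R^d)$ be the group of all orientation-preserving $C^\infty$ diffeomorphisms of $\R^d$, and let $\A_i$ be the subgroup of those that are axial in direction $i$. For $f\in\Diff(\R^d)$ we set
\begin{equation}\label{eq:depth}
\dep(f)\coloneqq\inf\left\{m\ge0:\ f=a_m\circ\dots\circ a_1,\quad a_j\in\A_1\cup\dots\cup\A_d\right\},
\end{equation}
with $\inf\varnothing=\infty$. Depth is subadditive under composition and invariant under inversion.

If $a\in\A_i$, then $\id+t(a-\id)\in\A_i$ for $t\in[0,1]$. Thus $a$ is the time-one map of a control system
\begin{equation}\label{eq:system}
\dot x(t)=u(t,x(t))\,e_i
\end{equation}
with a smooth scalar control $u$. Bounding \eqref{eq:depth} amounts to steering every $x\in\R^d$ to $f(x)$ while switching the active coordinate a bounded number of times.

\subsection{Main results}

\subsubsection{Controllability.}

Our starting point is an idea of \'Alvarez-L\'opez, Liverani and Zuazua \cite{ALZ}. They pass from the control of finitely many points to the control of whole cells of a partition. Each cell is first compressed to a very small ball, after which it can be moved as if it were a point. They call the resulting property \emph{simultaneous cell controllability}.

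We apply this principle to cells that are long curved tubes, with arcs in the role of points. For $d\ge4$ we prove the following.

\begin{itemize}[leftmargin=*,topsep=3pt,itemsep=2pt]
\item Any locally finite family of disjoint arcs can be steered onto a coordinate axis at bounded depth (Theorem~\ref{thm:arcs}). One coordinate is first turned into a clock along the arcs, and the others are then steered as functions of that clock.
\item Sufficiently narrow tubes can be compressed onto their cores, by any factor, at bounded depth. Consequently, whole tubes can be straightened simultaneously (Theorem~\ref{thm:tubes}).
\end{itemize}

\subsubsection{Factorization.}

These tools address the following \textbf{question}:
\begin{quote}
\emph{Is there a number of axial factors, depending only on the dimension, that suffices for every diffeomorphism of $\R^d$?}
\end{quote}

\noindent\textsc{Informal statement} (Theorems~\ref{thm:main}, \ref{thm:ulam} and \ref{thm:coupling}). For every $d\ge4$,
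\[
\sup_{f\in\Diff(\R^d)}\dep(f)<\infty .
\]
For $d\ge5$, every homeomorphism of $\R^d$ is therefore a uniform limit, on all of $\R^d$, of compositions of a fixed number of axial maps. This answers Ulam's question positively in these dimensions. For $d\ge4$, a fixed number of layers \eqref{eq:coupling} approximates every element of $\Diff(\R^d)$ uniformly on compact sets.

\medskip
In \cite{ALZ}, the layer between the cells is left uncontrolled and contributes a small error in $L^2$. An exact factorization cannot discard any set. We instead split the map into boundedly many factors, each of which is supported in one family of disjoint tubes.

\paragraph*{Related work.}
Local factorization into maps \eqref{eq:axial} is classical \cite[Theorem~10.7]{Rudin}. Haller and Teichmann \cite{HT} factor diffeomorphisms near the identity into fiber-preserving ones. Teshima et al.\ \cite{Teshima} and Ishikawa et al.\ \cite{Ishikawa} reduce the approximation of diffeomorphisms on compact sets to that of axial maps, and they prove $L^p$-universality of affine coupling flows. Their number of factors depends on the target and on the compact set. The density theorem of Anders\'en and Lempert \cite{AL} for the holomorphic analogue of \eqref{eq:coupling} also uses unboundedly many factors.

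Fixed depth is known for other targets or other building blocks. Koehler, Mehta and Risteski \cite{KMR} obtain it for affine couplings when the target is a linear map, or a distribution in the Wasserstein metric. Burago, Ivanov and Polterovich \cite{BIP} bound conjugation-invariant norms on diffeomorphism groups, and Rouhvarzi and Kratsios \cite{RK} bound the number of autonomous flows needed for compactly supported targets isotopic to the identity. The class of flows is invariant under changes of coordinates, whereas the class of axial maps is not. Most of our work consists in showing that a change of coordinates costs only a bounded depth. Finally, Abdelgalil and Georgiou \cite{AG} factor diffeomorphisms isotopic to the identity exactly into finitely many optimal transport maps, with a bound on their number near the identity. Corollary~\ref{cor:brenier} gives an approximate factorization on $\R^d$ whose length is the same for all targets.

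\subsubsection{The limits of low dimensions.}

The factorization theorem is false for $d=2$, as Eggleston's result already implies. We do not decide the case $d=3$, where our control of arcs breaks down. For $d=4$, we answer Ulam's question for diffeomorphisms and their uniform limits, but not for all homeomorphisms.

\subsection{Organization}

Section~\ref{s:control} states the controllability results for arcs and tubes. Section~\ref{s:reduction} reduces a general diffeomorphism to maps that are axial in curvilinear coordinates. Section~\ref{s:factor} combines the two and gives the applications. Section~\ref{s:conclusions} lists some remaining questions, and Section~\ref{s:proofs} contains the longer proofs.

\subsection*{Notation}

We write $[d]=\{1,\dots,d\}$, $I_R=[-R,R]^d$, and $e_1,\dots,e_d$ for the standard basis. Points are written $x=(x',y)\in\R^{d-1}\times\R$, and $\Pi(x)\coloneqq x'$. A line is \emph{vertical} if it is parallel to $e_d$. Cubes and rectangles have sides parallel to the axes. We use $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $B(p,r)$ for open balls. Smooth means $C^\infty$, and $fg$ stands for $f\circ g$. The symbol $C_d$ denotes a finite constant that depends only on $d$ and may change between occurrences.

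The support of a diffeomorphism is the closure of the set of points that it moves. A family of sets is \emph{locally finite} if each bounded subset of $\R^d$ meets only finitely many of them. Diffeomorphisms with pairwise disjoint, locally finite supports commute, and their product is a well-defined diffeomorphism.

\section{Controllability by axial maps}\label{s:control}

\subsection{Simultaneous arc controllability}

Finitely many points in general position can be controlled in two phases, by freezing one coordinate while steering the others and then exchanging roles. This is the scheme behind exact interpolation in \cite{ALZ}. For $d\ge4$ it extends to curves, because a generic projection of a curve to $\R^{d-1}$ is injective. In affine algebraic geometry, this is the rectification argument of Jelonek and Kaliman \cite{Jelonek,Kaliman}. We need a smooth version for infinitely many arcs.

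\begin{theorem}[Simultaneous arc controllability]\label{thm:arcs}
Let $d\ge4$. Let $\gamma_j:[-2,2]\to\R^d$ be smooth embeddings, indexed by a subset of $\N$, whose images are pairwise disjoint and locally finite. Then there is $c\in\Diff(\R^d)$ with $\dep(c)\le C_d$ such that
\[
c(\gamma_j(s))=(0,\,10j+s)\qquad\text{for all $j$ and all }s\in[-2,2].
\]
\end{theorem}

Neighboring curves may still wind around a straightened arc any number of times. This winding can also be removed at bounded depth, on a small neighborhood of the arc.

\begin{proposition}[Straightening near the arcs]\label{prop:germs}
Let $d\ge4$. Let $\psi_j$ be orientation-preserving smooth embeddings into $\R^d$ of open neighborhoods of $\{0\}\times[-2,2]$. Assume that the arcs $\psi_j(\{0\}\times[-2,2])$ are pairwise disjoint and locally finite. Then there are $\delta_j>0$ and $c\in\Diff(\R^d)$ with $\dep(c)\le C_d$ such that
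\[
\Pi\big(c(\psi_j(x',s))\big)=x'\qquad\text{whenever }|x'|\le\delta_j\text{ and }|s|\le1 .
\]
\end{proposition}

\subsection{Simultaneous tube controllability}

Proposition~\ref{prop:germs} gives no lower bound on the widths $\delta_j$, and they depend on the whole family of arcs. The tubes that we must control fill a fixed proportion of a coordinate chart, so refining the partition does not close this gap. We close it by compression.

\begin{definition}\label{def:system}
A \emph{box system} is a finite or countable family of orientation-preserving smooth embeddings $\varphi_k:(-4,4)^d\to\R^d$ whose images $U_k$ are pairwise disjoint and locally finite. Given diffeomorphisms $a_k$ supported in $I_3$, the \emph{transplant} of $(a_k)_k$ is the diffeomorphism of $\R^d$ that equals $\varphi_ka_k\varphi_k^{-1}$ on each $U_k$ and the identity elsewhere.
\end{definition}

For a fixed box system, transplanting respects composition. The next result bounds the depth of axial motions inside small cells, however strong these motions are. It holds in every dimension $d\ge2$.

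\begin{proposition}[Motions inside small cells]\label{prop:cells}
Let $d\ge2$. For every box system $(\varphi_k)_k$ there are numbers $\rho_k>0$ with the following property. Let $i\in[d]$, and let each $a_k$ be a finite product of elements of $\A_i$ whose supports are pairwise disjoint, lie in $I_3$, and have diameter at most $\rho_k$. Then the transplant of $(a_k)_k$ has depth at most $C_d$.
\end{proposition}

Compressing the cross-section of a narrow tube is a composition of boundedly many such motions. Together with Proposition~\ref{prop:germs}, this gives our main controllability result.

\begin{theorem}[Simultaneous tube controllability]\label{thm:tubes}
Let $d\ge4$. For every box system $(\varphi_k)_k$ there are numbers $\sigma_k\in(0,1]$ with the following property. For each $k$, let $(D_{k\alpha})_\alpha$ be a finite family of pairwise disjoint closed cubes of side $\sigma_k$ in $[-2,2]^{d-1}$. Then there is $c\in\Diff(\R^d)$ with $\dep(c)\le C_d$ that maps each curve
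\begin{equation}\label{eq:curves}
\varphi_k\big(\{x'\}\times[-1,1]\big),\qquad x'\in\textstyle\bigcup_\alpha D_{k\alpha},
\end{equation}
into a vertical line.
\end{theorem}

The charts influence only the mesh sizes $\sigma_k$. The depth is independent of the charts and of the number of tubes.

\subsection{Low dimensions}

In the plane, a winding number prevents any uniform bound.

\begin{remark}[The planar obstruction]\label{rem:plane}
Let $d=2$. The Jacobian matrix of an element of $\A_1\cup\A_2$ has positive eigenvalues, so it never sends a nonzero vector to a negative multiple of itself. Hence, if $\dep(f)\le m$, the vector field $x\mapsto Df(x)e_1$ has a continuous argument with absolute value at most $m\pi$. For the twist $f(z)=ze^{\mathrm i|z|^2}$ of the complex plane, this argument equals $t^2+\arctan(2t^2)$ at the real point $z=t$, up to a constant. Thus $\dep(f)=\infty$.
\end{remark}

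The obstruction comes from the infinite fundamental group of $\SO(2)$, and it disappears for $d=3$. In that dimension, however, the planar projections of an arc may all have crossings, so the proof of Theorem~\ref{thm:arcs} does not apply.

\medskip
\noindent\textbf{Open Problem.} \emph{Is the depth bounded on $\Diff(\R^3)$?}

\section{Reduction to box maps}\label{s:reduction}

The results of this section hold for all $d\ge2$. They describe an arbitrary diffeomorphism in terms of maps to which Theorem~\ref{thm:tubes} applies.

\begin{definition}\label{def:box}
A \emph{box map} is the transplant, through some box system, of a family of maps $a_k\in\A_d$ supported in $I_1$.
\end{definition}

The class of box maps is closed under inversion. It is also closed under conjugation by any $h\in\Diff(\R^d)$, since $(h\varphi_k)_k$ is again a box system. Let $S(x)\coloneqq2x$.

\begin{proposition}[Two dilations]\label{prop:dilations}
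Every $f\in\Diff(\R^d)$ can be written as
\[
f=c\,\big(h_1^{-1}S^{-1}h_1\big)\big(h_2^{-1}Sh_2\big),\qquad c,h_1,h_2\in\Diff(\R^d),\quad\dep(c)\le C_d .
\]
\end{proposition}

\begin{proposition}\label{prop:S}
The dilation $S$ is a composition of $d\,2^d$ box maps.
\end{proposition}

To pass from boxes to tubes, we split an axial map by means of a partition of unity in the variables that it leaves fixed.

\begin{lemma}[Splitting]\label{lem:split}
Let $a\in\A_i$, and let $\theta_1,\dots,\theta_m\ge0$ be smooth functions of $\hat x_i$ with sum $1$. Then $a=b_m\cdots b_1$, where $b_j\in\A_i$ and
\[
\supp b_j\subset\supp a\cap\{x:\hat x_i\in\supp\theta_j\}.
\]
\end{lemma}

\begin{proof}
Let $a^{(j)}\coloneqq\id+(\theta_1+\dots+\theta_j)(a-\id)$, with $a^{(0)}=\id$. On each line parallel to $e_i$, this map is a convex combination of two increasing diffeomorphisms of $\R$. Hence $a^{(j)}\in\A_i$. Set $b_j\coloneqq a^{(j)}(a^{(j-1)})^{-1}$. It fixes every fixed point of $a$, and it is the identity on every line on which $\theta_j=0$.
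\end{proof}

We always use partitions of the following kind. Given $\sigma>0$, let
\begin{equation}\label{eq:intervals}
J_l\coloneqq\left[\tfrac34\sigma l,\ \tfrac34\sigma l+\sigma\right],\qquad l\in\Z .
\end{equation}
The interiors of these intervals cover $\R$, and distinct intervals whose indices have equal parity are disjoint. So there are smooth functions $\theta_0,\theta_1\ge0$ with $\theta_0+\theta_1=1$, supported in the union of the even and of the odd intervals, respectively. We call them the \emph{alternating partition} of mesh $\sigma$. Taking products gives the alternating partition of $\R^{d-1}$. It consists of $2^{d-1}$ functions, each supported in a locally finite union of pairwise disjoint closed cubes of side $\sigma$. The use of boundedly many families of separated cubes is familiar from Kolmogorov's superposition theorem \cite{Kolmogorov}.

\section{Factorization via simultaneous tube controllability}\label{s:factor}

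\subsection{The uniform bound and Ulam's problem}

\begin{theorem}[Uniform axial factorization]\label{thm:main}
For every $d\ge4$ there is $L_d\in\N$ such that every $f\in\Diff(\R^d)$ is a composition of at most $L_d$ orientation-preserving axial diffeomorphisms.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:dilations} and~\ref{prop:S}, $f$ is the composition of a map of depth at most $C_d$ and of $2d\,2^d$ box maps. It therefore suffices to bound the depth of a box map, given by data $(\varphi_k,a_k)_k$.

Let $\sigma_k$ be as in Theorem~\ref{thm:tubes}. Apply Lemma~\ref{lem:split} to each $a_k$, using the alternating partition of $\R^{d-1}$ of mesh $\sigma_k$. This writes the box map as a composition of $2^{d-1}$ box maps. Let $g$ be one of them. In the chart $\varphi_k$, it is an element of $\A_d$ supported in $\bigcup_\alpha D_{k\alpha}\times[-1,1]$, where the $D_{k\alpha}$ are pairwise disjoint closed cubes of side $\sigma_k$ meeting $[-1,1]^{d-1}$. These cubes lie in $[-2,2]^{d-1}$.

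If $g(x)\ne x$, then $x$ and $g(x)$ lie on the same curve \eqref{eq:curves}. With $c$ from Theorem~\ref{thm:tubes}, the map $cgc^{-1}$ thus moves every point vertically, so it belongs to $\A_d$. We conclude that $\dep(g)\le2\dep(c)+1\le C_d$.
\end{proof}

\begin{remark}[Size of the bound]\label{rem:size}
The proofs give $L_d\le C^d$ for an absolute constant $C$. The exponential factors come from the numbers of classes in Proposition~\ref{prop:cells} and in the alternating partitions. The dilation $S$ shows that $L_d\ge d$. We make no claim of sharpness.
\end{remark}

To pass to homeomorphisms we use the following consequence of smoothing theory.
\begin{quote}
(\textsc{Smoothing}) \emph{Let $d\ge5$, let $h$ be a homeomorphism of $\R^d$, and let $\varepsilon:\R^d\to(0,\infty)$ be continuous. Then there is a smooth diffeomorphism $f$ of $\R^d$ with $|f(x)-h(x)|<\varepsilon(x)$ for all $x$.}
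\end{quote}
Indeed, all smooth structures on the contractible manifold $\R^d$ are concordant \cite[Essay~IV]{KS}, and concordant structures are related by an $\varepsilon$-isotopy \cite[Essay~I]{KS}. Results of this type go back to Connell \cite{Connell}. This is the only non-elementary result that we use, and it enters only in the next theorem.

\begin{theorem}[Ulam's problem]\label{thm:ulam}
Let $d\ge5$ and $L\coloneqq L_d+1$. For every homeomorphism $h$ of $\R^d$ and every continuous $\varepsilon:\R^d\to(0,\infty)$, there are axial diffeomorphisms $a_1,\dots,a_L$ such that
\[
|h(x)-a_L\circ\dots\circ a_1(x)|<\varepsilon(x)\qquad\text{for all }x\in\R^d .
\]
For $d=4$, the same holds whenever some diffeomorphism $f$ satisfies $|f-h|<\varepsilon$.
\end{theorem}

\begin{proof}
Choose a diffeomorphism $f$ with $|f-h|<\varepsilon$. If it reverses orientation, compose it with the axial reflection $x_1\mapsto-x_1$. Then apply Theorem~\ref{thm:main}, adding identity factors if necessary.
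\end{proof}

\subsection{Fixed-depth universality for normalizing flows}

The factors in Theorem~\ref{thm:main} involve arbitrary functions of $d$ variables. For approximation on compact sets, they can be replaced by the layers \eqref{eq:coupling}, which involve only functions of $d-1$ variables.

\begin{theorem}[Affine coupling flows]\label{thm:coupling}
Let $d\ge4$. Every $f\in\Diff(\R^d)$ is a locally uniform limit of compositions of $23L_d$ layers \eqref{eq:coupling} with smooth $s$ and $t$.
\end{theorem}

Composition of continuous maps of $\R^d$ is continuous for locally uniform convergence. So $s$ and $t$ may be taken from any class that is dense in the continuous functions, such as shallow ReLU networks. Only the size of these networks then depends on the target and on the accuracy. No auxiliary dimensions are added.

Our last application concerns \emph{Brenier maps}, by which we mean gradients of smooth functions whose Hessian is bounded below by a positive multiple of the identity. They are optimal transport maps for the quadratic cost. The anisotropic scaling below is the one that relates Brenier maps to triangular maps in \cite{CGS}.

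\begin{corollary}[Optimal transport maps]\label{cor:brenier}
Let $d\ge4$. Every $f\in\Diff(\R^d)$ is a locally uniform limit of compositions of $2L_d$ Brenier maps.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} and the symmetry of the coordinates, it suffices to approximate $a=(x',g)\in\A_d$ by compositions of two Brenier maps. On a given compact set, $a$ agrees with a compactly supported element of $\A_d$, obtained by cutting off the control in \eqref{eq:system}. So assume that $a$ has compact support. Let
\[
\Psi(x',y)\coloneqq\int_{-\infty}^y\big(g(x',s)-s\big)\,\mathrm ds,\qquad
\Phi_\varepsilon(x',y)\coloneqq\tfrac12|x'|^2+\varepsilon\left(\tfrac12y^2+\Psi(x',y)\right).
\]
All derivatives of $\Psi$ are bounded, and $\inf\partial_yg>0$. The Hessian of $\Phi_\varepsilon$ has diagonal blocks $I+O(\varepsilon)$ and $\varepsilon\,\partial_yg$, and off-diagonal blocks $O(\varepsilon)$. It is therefore uniformly positive definite for each small $\varepsilon>0$. Following $\nabla\Phi_\varepsilon$ by the Brenier map $(x',y)\mapsto(x',y/\varepsilon)$ gives $(x'+\varepsilon\nabla_{x'}\Psi,\,g)$, which converges uniformly to $a$.
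\end{proof}

\section{Conclusions and perspectives}\label{s:conclusions}

Compressing cells before routing them separates the geometric complexity of a map from the number of control phases needed to realize it. Applied to tubes, this principle bounds the axial depth of all diffeomorphisms of $\R^d$ for $d\ge4$, and it resolves Ulam's approximation problem for $d\ge5$. Several questions remain.

\paragraph{Dimensions three and four.}
The hypothesis $d\ge4$ is used only in Theorem~\ref{thm:arcs} and Proposition~\ref{prop:germs}. A three-dimensional version of the latter would extend Theorem~\ref{thm:main} to $\R^3$. For $d=4$, what is missing is (\textsc{Smoothing}). The relation between homeomorphisms and smooth maps in this dimension is subject to obstructions from gauge theory; see \cite{DS}.

\paragraph{The optimal depth.}
We do not know where $L_d$ lies between $d$ and $C^d$, or whether it can be chosen polynomial in $d$.

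\paragraph{Conditioning.}
Our factors may be far more distorted than the map that they represent, because the tubes are compressed by a factor over which we have no control. A trade-off between depth and the Lipschitz constants of the layers would be needed for quantitative applications.

\section{Proofs}\label{s:proofs}

\subsection{Elementary controls}

\begin{lemma}\label{lem:elementary}
Let $d\ge2$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item If $f:\R^d\to\R^d$ is smooth and $\|Df-I\|\le1/2$ everywhere, then $f\in\Diff(\R^d)$ and $\dep(f)\le d$.
\item Every orientation-preserving affine map has depth at most $C_d$.
\item Let $d\ge4$, and let $A:\R\to\GL(d-1)$ and $b:\R\to\R^{d-1}$ be smooth. Then the map $(x',y)\mapsto(A(y)x'+b(y),\,y)$ has depth at most $C_d$.
\end{enumerate}
\end{lemma}

Part (iii) is a simple instance of the bounded factorization of matrix-valued functions studied by Thurston and Vaserstein \cite{TV}. We include a direct proof.

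\begin{proof}
For a map $f$, let $F_j\coloneqq(f_1,\dots,f_j,x_{j+1},\dots,x_d)$ and $F_0\coloneqq\id$. If all the $F_j$ lie in $\Diff(\R^d)$, then $F_jF_{j-1}^{-1}\in\A_j$, and so $\dep(f)\le d$. In case (i) we have $\|DF_j-I\|\le1/2$. Hence $F_j-\id$ is a contraction and $F_j\in\Diff(\R^d)$.

The same criterion applies to the translation parts in (ii) and (iii). It also applies to the linear parts whenever all leading principal minors are positive. This covers upper triangular matrices with positive diagonal, and matrices within distance $1/2$ of $I$.

By the Gram--Schmidt factorization, which is smooth, only rotations remain. If $\xi$ is skew-symmetric and $\|\xi\|\le2\pi$, then $e^\xi=(e^{\xi/20})^{20}$ with $\|e^{\xi/20}-I\|\le1/2$. Every constant rotation is of this form, which proves (ii). For (iii), it suffices to show the following for $m\ge3$: every smooth $Q:\R\to\SO(m)$ is a product of $2(m-2)$ maps $e^{\xi(y)}$, with $\xi$ smooth, skew-symmetric and $\|\xi\|\le2\pi$.

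For $m=3$, lift $Q$ to a smooth curve $q$ of unit quaternions. By Sard's theorem it misses some point $-q_0$. Then $q_0^{-1}q(y)=\exp w(y)$, where $w$ is smooth, purely imaginary, and $|w|<\pi$. Hence $Q(y)=Q_0e^{\xi(y)}$ with $Q_0$ constant and $\|\xi\|=2|w|<2\pi$.

For $m>3$, the curve $Q(y)e_m$ misses some point $-v\in\Sph^{m-1}$. Choose $Q_0\in\SO(m)$ with $Q_0e_m=v$. The curve $Q_0^{-1}Q(y)e_m$ misses $-e_m$. In geodesic coordinates centered at $e_m$, it therefore equals $e^{\xi(y)}e_m$, where $\xi=we_m^\top-e_mw^\top$ for a smooth $w\perp e_m$ with $|w|<\pi$. The rotation $e^{-\xi(y)}Q_0^{-1}Q(y)$ fixes $e_m$, and we conclude by induction on $m$.
\end{proof}

\begin{lemma}[Cutoff]\label{lem:cutoff}
Let $\chi:B(p,2r)\to\R^d$ be smooth, with $\chi(p)=p$ and $\|D\chi-I\|\le1/10$. Then there is $\tilde\chi\in\Diff(\R^d)$, supported in $B(p,2r)$, such that $\tilde\chi=\chi$ on $B(p,r)$ and $\|D\tilde\chi-I\|\le1/2$. Moreover, $\tilde\chi^{-1}(B(p,r/2))\subset B(p,r)$.
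\end{lemma}

\begin{proof}
Take $\zeta\in C_c^\infty(B(p,2r);[0,1])$ equal to $1$ on $B(p,r)$, with $|\nabla\zeta|\le2/r$. Set $\tilde\chi\coloneqq\id+\zeta\cdot(\chi-\id)$. Then
\[
\|D\tilde\chi-I\|\le\frac1{10}+\frac2r\cdot\frac{2r}{10}=\frac12 .
\]
The last assertion follows from $|\tilde\chi(z)-p|\ge|z-p|/2$.
\end{proof}

We shall also use the following observation. Suppose that $a\in\A_i$ is supported in a locally finite union of pairwise disjoint compact rectangles. Then $a$ permutes the rectangles and fixes their boundaries, so it preserves each of them. It is thus a product of elements of $\A_i$, one supported in each rectangle.

\subsection{Proofs of Section \ref*{s:control}}

\subsubsection{Proof of Theorem \ref*{thm:arcs}}

The union $\Gamma$ of the arcs is closed. We apply a bounded number of maps of bounded depth, and after each of them we keep the names $\Gamma$ and $\gamma_j$ for the images.

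\smallskip
\noindent\textbf{Step 1.} The set $\Pi(\Gamma)$ has measure zero in $\R^{d-1}$. After a translation, $\Gamma$ is therefore disjoint from the axis $\{0\}\times\R$. The function $\delta(y)\coloneqq\dist((0,y),\Gamma)$ is continuous and positive. Choose a smooth $\mu>0$ with $\mu(y)\ge|y|/\delta(y)$. Since $|x'|\ge\delta(y)$ on $\Gamma$, the map $(x',y)\mapsto(\mu(y)x',y)$ sends $\Gamma$ into the cone $\{|y|\le|x'|\}$. Its depth is bounded by Lemma~\ref{lem:elementary}(iii).

\smallskip
\noindent\textbf{Step 2.} Consider the directions of the secants joining two distinct points of $\Gamma$, together with the tangent directions of the arcs. They form a countable union of smooth images of manifolds of dimension at most two. As $d-1\ge3$, this set has measure zero in $\Sph^{d-1}$. So there is $w\in\R^{d-1}$ with $|w|\le1/2$ such that $(w,1)$ is parallel to no secant and no tangent.

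Apply the linear map $(x',y)\mapsto(x'-yw,y)$. Afterwards $\Pi$ is injective on $\Gamma$, each $\Pi\gamma_j$ is an immersion, and $|y|\le2|x'|$ on $\Gamma$. By the last inequality, a bounded subset of $\R^{d-1}$ meets only finitely many of the projected arcs. Thus the $\Pi\gamma_j$ are embeddings with pairwise disjoint, locally finite images.

\smallskip
\noindent\textbf{Step 3.} By local extension and a partition of unity, there is a smooth $u:\R^{d-1}\to\R$ with
\[
u(\Pi\gamma_j(s))=10j+s-\gamma_j(s)\cdot e_d\qquad\text{for all $j$ and }s\in[-2,2].
\]
The axial map $(x',y)\mapsto(x',y+u(x'))$ takes $\gamma_j(s)$ to $(\Pi\gamma_j(s),10j+s)$. The last coordinate now determines both $j$ and $s$. Choose a smooth $b:\R\to\R^{d-1}$ with $b(10j+s)=\Pi\gamma_j(s)$. The map $(x',y)\mapsto(x'-b(y),y)$ completes the construction. \qed

\subsubsection{Proof of Proposition \ref*{prop:germs}}

\noindent\textbf{Step 1.} Theorem~\ref{thm:arcs} gives $c_1$ with $c_1\psi_j(0,s)=(0,10j+s)$ for $|s|\le2$. The last column of $D(c_1\psi_j)(0,s)$ is $e_d$. Since this matrix has positive determinant, its upper left block
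\[
A(10j+s)\coloneqq\partial_{x'}(\Pi c_1\psi_j)(0,s)
\]
lies in $\GL(d-1)$. This group is connected, so $A$ extends from the intervals $[10j-2,10j+2]$ to a smooth map $\R\to\GL(d-1)$. Let
\[
c_2(x',y)\coloneqq(A(y)^{-1}x',y),\qquad E_j\coloneqq c_2c_1\psi_j .
\]
Lemma~\ref{lem:elementary}(iii) gives $\dep(c_2)\le C_d$. For $|s|\le2$ we have
\begin{equation}\label{eq:jet}
E_j(0,s)=(0,10j+s),\qquad\Pi\circ DE_j(0,s)=\Pi .
\end{equation}

\smallskip
\noindent\textbf{Step 2.} The map $H_j\coloneqq\Pi E_j^{-1}-\Pi$ is defined near the segment $\{0\}\times[10j-2,10j+2]$. By \eqref{eq:jet}, both $H_j$ and $DH_j$ vanish on this segment. Hence, for some constant $M_j$,
\[
|H_j(x',y)|\le M_j|x'|^2,\qquad\|DH_j(x',y)\|\le M_j|x'|
\]
when $|y-10j|\le2$ and $|x'|$ is small. Fix $\zeta\in C_c^\infty(\R^{d-1})$ equal to $1$ near the origin, and $\omega\in C_c^\infty((-2,2))$ equal to $1$ on $[-3/2,3/2]$. For small $\varepsilon_j>0$, set
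\[
c_3(x',y)\coloneqq\Big(x'+\sum_j\zeta(x'/\varepsilon_j)\,\omega(y-10j)\,H_j(x',y),\ y\Big).
\]
The summands have disjoint supports, and the derivative of the $j$-th one is $O(\varepsilon_j)$. We may therefore choose the $\varepsilon_j$ so that $\|Dc_3-I\|\le1/2$, and then $\dep(c_3)\le d$.

Near $\{0\}\times[10j-1,10j+1]$ we have $\Pi c_3=\Pi E_j^{-1}$. Thus $\Pi c_3E_j=\Pi$ near $\{0\}\times[-1,1]$, and $c\coloneqq c_3c_2c_1$ has the required property. \qed

\subsubsection{Proof of Proposition \ref*{prop:cells}}

On a small ball, the curves along which the transplant acts are nearly parallel. We sort these balls into boundedly many classes, according to position and direction, and straighten each class at once. Fix a set $V\subset\Sph^{d-1}$ of at most $41^d$ points such that every unit vector is within $1/20$ of $V$.

\smallskip
\noindent\textbf{Step 1.} Fix $k$ and $i$. For $p=\varphi_k(q)$ with $q\in I_3$, let $A_p\coloneqq D\varphi_k(q)$. Choose $v_p\in V$ and a rotation $R_p$ such that
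\[
R_pv_p=\frac{A_pe_i}{|A_pe_i|},\qquad\|R_p-I\|\le\frac1{20}.
\]
Define
\[
\Lambda_p(z)\coloneqq q+A_p^{-1}R_p(z-p),\qquad\chi_p\coloneqq\varphi_k\Lambda_p .
\]
The affine map $\Lambda_p$ takes lines parallel to $v_p$ to lines parallel to $e_i$. Also $\chi_p(p)=p$ and $D\chi_p(z)=D\varphi_k(\Lambda_pz)A_p^{-1}R_p$. Since $I_3$ is compact, there is $r_k>0$, independent of $p$ and $i$, such that $B(p,2r_k)\subset U_k$, the map $\chi_p$ is defined on this ball, and $\|D\chi_p-I\|\le1/10$ there. Let $\tilde\chi_p$ be given by Lemma~\ref{lem:cutoff}.

Choose $\rho_k$ so that $\varphi_k$ maps subsets of $I_3$ of diameter at most $\rho_k$ to sets of diameter less than $r_k/4$.

\smallskip
\noindent\textbf{Step 2.} Let $P_k$ be a maximal subset of $\varphi_k(I_3)$ with mutual distances at least $r_k/4$. For each factor of $a_k$, the image of its support under $\varphi_k$ lies in $B(p,r_k/2)$ for some $p\in P_k$. Assign the factor to one such $p$. Let $a_{k,p}\in\A_i$ be the product of the factors assigned to $p$, and let $g_p$ be $\varphi_ka_{k,p}\varphi_k^{-1}$, extended by the identity. The maps $g_p$ have pairwise disjoint supports, and the transplant is their product over all $k$ and all $p\in P_k$.

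Since $\supp g_p\subset B(p,r_k/2)$, Lemma~\ref{lem:cutoff} shows that $\tilde\chi_p^{-1}g_p\tilde\chi_p$ is supported in $B(p,r_k)$, where $\tilde\chi_p=\varphi_k\Lambda_p$. On its support, this map therefore equals $\Lambda_p^{-1}a_{k,p}\Lambda_p$. In particular, it moves every point parallel to $v_p$.

\smallskip
\noindent\textbf{Step 3.} By comparing volumes, at most $33^d$ points of $P_k$ lie within distance $4r_k$ of a given point of $P_k$. A greedy coloring thus splits $P_k$ into $33^d$ classes, within which all mutual distances exceed $4r_k$. Use the same colors for every $k$, and refine the classes according to the value of $v_p$. This splits $\bigcup_kP_k$ into at most $33^d\,41^d$ classes.

Fix a class $P$, with common direction $v$. The associated balls $B(p,2r_k)$ are pairwise disjoint and locally finite. Hence $\chi\coloneqq\prod_{p\in P}\tilde\chi_p$ satisfies $\|D\chi-I\|\le1/2$, and $\dep(\chi)\le d$. By Step~2, the diffeomorphism
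\[
\chi^{-1}\Big(\prod_{p\in P}g_p\Big)\chi
\]
moves every point parallel to $v$. It is conjugate by a rotation to an element of $\A_d$. Lemma~\ref{lem:elementary}(ii) now gives $\dep(\prod_{p\in P}g_p)\le C_d$, and we sum over the classes. \qed

\subsubsection{Proof of Theorem \ref*{thm:tubes}}

Let $\rho_k$ be as in Proposition~\ref{prop:cells}, and set $\sigma_k\coloneqq\min\{\rho_k,1\}/(2d)$. Let $z_{k\alpha}$ be the center of $D_{k\alpha}$. The order of the choices matters: we fix the straightening map first and the amount of compression afterwards.

\paragraph{Straightening.}
The arcs $\varphi_k(\{z_{k\alpha}\}\times[-2,2])$ are pairwise disjoint and locally finite. Apply Proposition~\ref{prop:germs} to the maps $(x',s)\mapsto\varphi_k(z_{k\alpha}+x',s)$. We obtain numbers $\delta_{k\alpha}>0$ and a map $c'$ with $\dep(c')\le C_d$ such that
\begin{equation}\label{eq:straight}
\Pi c'\varphi_k(z_{k\alpha}+x',s)=x'\qquad\text{for }|x'|\le\delta_{k\alpha},\ |s|\le1 .
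\end{equation}
For each $k$, choose $\tau_k>0$ so that $e^{-\tau_k}\diam D_{k\alpha}\le\delta_{k\alpha}$ for all of the finitely many $\alpha$.

\paragraph{Compression.}
For each $k$, choose pairwise disjoint closed cubes $D'_{k\alpha}\subset[-3,3]^{d-1}$ of side at most $2\sigma_k$, with $D_{k\alpha}$ in the interior of $D'_{k\alpha}$. Let $\zeta_{k\alpha}$ be a smooth function supported in $D'_{k\alpha}\times[-2,2]$ and equal to $1$ on $D_{k\alpha}\times[-1,1]$. For $i\in[d-1]$, let $\kappa_{k,i}\in\A_i$ be the time-$\tau_k$ map of the vector field
\[
-\sum_\alpha\zeta_{k\alpha}(x)\,\big(x_i-(z_{k\alpha})_i\big)\,e_i .
\]
It maps $D_{k\alpha}\times[-1,1]$ into itself, and there it multiplies $x_i-(z_{k\alpha})_i$ by $e^{-\tau_k}$. Thus $\kappa_k\coloneqq\kappa_{k,d-1}\cdots\kappa_{k,1}$ satisfies
\begin{equation}\label{eq:compress}
\kappa_k(x',s)=\big(z_{k\alpha}+e^{-\tau_k}(x'-z_{k\alpha}),\,s\big)\qquad\text{on }D_{k\alpha}\times[-1,1].
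\end{equation}
Let $c''$ be the transplant of $(\kappa_k)_k$.

To bound its depth, apply Lemma~\ref{lem:split} to $\kappa_{k,i}$ with the alternating partition of mesh $\sigma_k$ in the variable $x_d$. This is allowed because $i\ne d$. Each of the two resulting factors is supported in finitely many pairwise disjoint rectangles $D'_{k\alpha}\times J_l\subset I_3$, of diameter at most $2\sqrt d\,\sigma_k\le\rho_k$. Hence $c''$ is a composition of $2(d-1)$ transplants to which Proposition~\ref{prop:cells} applies. This gives $\dep(c'')\le C_d$, whatever the values of the $\tau_k$.

\paragraph{Composition.}
Set $c\coloneqq c'c''$. For $x'\in D_{k\alpha}$ and $|s|\le1$, equations \eqref{eq:compress} and \eqref{eq:straight} yield
\[
\Pi c\varphi_k(x',s)=\Pi c'\varphi_k\kappa_k(x',s)=e^{-\tau_k}(x'-z_{k\alpha}).
\]
The right-hand side does not depend on $s$, which is the claim. \qed

\subsection{Proofs of Section \ref*{s:reduction}}

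\begin{proof}[Proof of Proposition~\ref{prop:dilations}]
After composing $f$ on the left with an affine map, we have $f(0)=0$ and $Df(0)=I$. Lemma~\ref{lem:cutoff}, applied on a small ball, gives a diffeomorphism of depth at most $d$ that agrees with $f$ near $0$. We absorb both maps into $c$, and so we may assume that $f=\id$ near $0$.

The function $m(t)\coloneqq\max_{|z|\le t}|f^{-1}(z)|$ is continuous, and it equals $t$ for small $t$. Choose a smooth $r:[0,\infty)\to[0,\infty)$ such that
\[
r'>0,\qquad r(t)=2t\text{ near }0,\qquad r(t)\ge2\max\{t,m(t)\}\text{ for all }t.
\]
Let $F_1(x)\coloneqq r(|x|)\,x/|x|$, with $F_1(0)=0$, and let $F_2\coloneqq F_1f$. Both maps belong to $\Diff(\R^d)$ and coincide with $S$ near $0$. Moreover,
\[
|F_1(x)|\ge2|x|,\qquad|F_2(x)|=r(|f(x)|)\ge2m(|f(x)|)\ge2|x| .
\]
Since $f=F_1^{-1}F_2$, it remains to conjugate each $F\in\{F_1,F_2\}$ to $S$.

We use the classical limit formula from linearization theory; see \cite{Sternberg}. We have $|F^{-1}(x)|\le|x|/2$ everywhere, and $F^{-1}=S^{-1}$ on some ball $B$ centered at $0$. Hence the sequence $S^lF^{-l}$ is eventually constant on each bounded set. Its limit $h$ is an injective, orientation-preserving local diffeomorphism with $hF=Sh$ and $h=\id$ on $B$. The image of $h$ contains $B$ and is invariant under $S$, so it is all of $\R^d$. Thus $h\in\Diff(\R^d)$ and $F=h^{-1}Sh$.
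\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:S}]
The map $S$ is a composition of $d$ maps, each conjugate by a rotation to $(x',y)\mapsto(x',2y)$. It suffices to write this last map as a composition of $2^d$ box maps.

Choose an increasing diffeomorphism $s_1$ of $\R$ such that, for all integers $l\ge0$,
\[
s_1(y)=y\ \text{ near }\pm16^l,\qquad s_1(y)=2y\ \text{ near }\pm4\cdot16^l .
\]
This is possible because $16^l<8\cdot16^l<16^{l+1}$. Let $s_2(y)\coloneqq s_1^{-1}(2y)$, so that $s_1s_2(y)=2y$ and $s_2$ is the identity near the points $\pm4\cdot16^l$. Each $s_j$ is then supported in a locally finite union of pairwise disjoint compact intervals.

Apply Lemma~\ref{lem:split} to $(x',y)\mapsto(x',s_j(y))$, with the alternating partition of $\R^{d-1}$ of mesh $1$. We obtain $2^{d-1}$ elements of $\A_d$, each supported in a locally finite union of pairwise disjoint compact rectangles $Q_k$. Enlarge these rectangles slightly to open rectangles $U_k$ that are still disjoint and locally finite. Let $\varphi_k:(-4,4)^d\to U_k$ be a product of increasing one-variable diffeomorphisms with $\varphi_k(I_1)=Q_k$. These charts preserve the vertical direction, so each of the $2^{d-1}$ elements is a box map.
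\end{proof}

\subsection{Proof of Theorem \ref*{thm:coupling}}

Let $\CC_m$ be the set of locally uniform limits of compositions of $m$ smooth layers \eqref{eq:coupling}. It is closed, and $\CC_m\circ\CC_l\subset\CC_{m+l}$. The identity is a layer. By Theorem~\ref{thm:main} and the symmetry of the coordinates, it suffices to prove that $\A_d\subset\CC_{23}$. We write $x=(u,z,y)$, where $u=x_1$ and $z=(x_2,\dots,x_{d-1})$.

\smallskip
\noindent\textbf{Step 1.} We show that $a\in\CC_3$ whenever $a(u,z,y)=(u,z,g_z(y))$ belongs to $\A_d$, with $g_z$ independent of $u$. We store one variable at a small scale inside another, a device also used in \cite{KMR}. For $\varepsilon>0$, apply in order the three layers
\[
u\leftarrow\varepsilon u+y,\qquad
y\leftarrow y+g_z(u)-u,\qquad
u\leftarrow\varepsilon^{-1}g_z'\big(g_z^{-1}(y)\big)\big(u-g_z^{-1}(y)\big).
\]
Starting from $(u,z,y)$, the first two layers produce
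\[
u_1=y+\varepsilon u,\qquad y_1=g_z(y)+\varepsilon u\,\big(g_z'(y)-1\big)+O(\varepsilon^2),
\]
where the error is locally uniform. Consequently,
\[
g_z^{-1}(y_1)=y+\varepsilon u\left(1-\frac1{g_z'(y)}\right)+O(\varepsilon^2),\qquad
u_1-g_z^{-1}(y_1)=\frac{\varepsilon u}{g_z'(y)}+O(\varepsilon^2).
\]
The output of the third layer is $(u,z,g_z(y))+O(\varepsilon)$, as required.

\smallskip
\noindent\textbf{Step 2.} Now let $a\in\A_d$ be arbitrary. Since $\CC_{23}$ is closed, it suffices to approximate $a$ on $I_R$ by elements of $\CC_{23}$, for each $R>0$. By cutting off the control in \eqref{eq:system}, we may assume that $a$ is supported in the interior of $I_{R'}$ for some $R'\ge R$.

Let $T$ be the translation by $2R'e_d$, and let $b\coloneqq TaT^{-1}$. The support of $b$ is disjoint from $I_R$, so $a=T^{-1}bTb^{-1}$ on $I_R$. This is the usual displacement identity; compare \cite{BIP}. Let $\theta_0,\theta_1$ be the alternating partition of mesh $\sigma$, and define the layers
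\[
T_n(x)\coloneqq x+2R'\theta_n(u)\,e_d,\qquad n\in\{0,1\}.
\]
Then $T=T_1T_0$, and therefore
\begin{equation}\label{eq:conjugates}
a=T^{-1}\big(bT_1b^{-1}\big)\big(bT_0b^{-1}\big)\qquad\text{on }I_R .
\end{equation}
Write $b(u,z,y)=(u,z,\beta_{u,z}(y))$, and set
\[
F(u,z,y,t)\coloneqq\beta_{u,z}\big(\beta_{u,z}^{-1}(y)+t\big).
\]
This function is globally Lipschitz, because $b$ has compact support. The map $bT_nb^{-1}$ acts on the vertical line over $(u,z)$ by $y\mapsto F(u,z,y,2R'\theta_n(u))$.

\smallskip
\noindent\textbf{Step 3.} Fix $n$. Consider the finitely many intervals $J_l$ from \eqref{eq:intervals} that meet $[-R,R]$ and satisfy $l\equiv n\pmod2$, and let $u_l$ be their centers. Choose a smooth $\nu:\R\to\R$ equal to $3R'l$ on each such $J_l$. Let $W(x)\coloneqq x+\nu(u)e_2$, which is a single layer.

Define $\hat b\in\A_d$, acting independently of $u$, as follows. If $|x_2-3R'l|\le R'$ for one of these indices $l$, it acts on the vertical line over $(u,x_2,\dots,x_{d-1})$ by
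\[
\beta_{u_l,\,(x_2-3R'l,\,x_3,\dots,x_{d-1})}.
\]
On all other vertical lines it is the identity. The slabs in this definition are disjoint, and $\hat b$ is the identity near their boundaries, so $\hat b$ is smooth. By Step~1, both $\hat b$ and $\hat b^{-1}$ belong to $\CC_3$.

It follows that $b_n\coloneqq W^{-1}\hat bW\in\A_d$ and its inverse belong to $\CC_5$, and that $b_nT_nb_n^{-1}\in\CC_{11}$. Let $(u,z)\in[-R,R]^{d-1}$. If $u$ lies in one of the chosen intervals $J_l$, then $b_n$ acts on the line over $(u,z)$ by $\beta_{u_l,z}$. Thus $b_nT_nb_n^{-1}$ acts there by
\[
y\mapsto F(u_l,z,y,2R'\theta_n(u)).
\]
Otherwise $\theta_n(u)=0$, and both $b_nT_nb_n^{-1}$ and $bT_nb^{-1}$ are the identity on that line. In either case the two maps differ by $O(\sigma)$, uniformly on $[-R,R]^{d-1}\times\R$.

All of these maps preserve each vertical line, and $F$ is Lipschitz in $y$. Comparing with \eqref{eq:conjugates}, we find that
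\[
T^{-1}\big(b_1T_1b_1^{-1}\big)\big(b_0T_0b_0^{-1}\big)\in\CC_{23}
\]
differs from $a$ by $O(\sigma)$ on $I_R$. Letting $\sigma\to0$ completes the proof. \qed

\end{document}
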